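\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{question}{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\tM}{\widetilde M}
\newcommand{\tf}{\tilde f}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Anosov diffeomorphisms and connected sums]{Anosov diffeomorphisms and connected sums of aspherical manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that an Anosov diffeomorphism of a manifold whose fundamental group has more than one end must have exponentially large fixed point classes. It follows that, in every dimension, no non-trivial connected sum of aspherical locally homogeneous manifolds carries an Anosov diffeomorphism, transitive or not. For transitive diffeomorphisms we exclude arbitrary aspherical summands. More generally, we settle the homotopical form of a question of Smale for transitive Anosov diffeomorphisms of $n$-manifolds with $(n-2)$-connected universal cover: such a manifold is aspherical.
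\end{abstract}

\maketitle

\section{Introduction}

A diffeomorphism $f$ of a closed connected smooth $n$-manifold $M$ is called \emph{Anosov} if there is an invariant splitting $TM=E^u\oplus E^s$ such that $Df$ uniformly expands $E^u$ and uniformly contracts $E^s$. We write $u$ and $s$ for the ranks of these bundles. We call $f$ \emph{transitive} if it has a dense orbit, and $M$ \emph{aspherical} if its universal cover $\tM$ is contractible. Background on hyperbolic dynamics can be found in \cite{KH,Shub}.

Every known Anosov diffeomorphism is conjugate to an affine map of an infranilmanifold. When one of the two bundles has rank one, the manifold is determined by a theorem of Franks and Newhouse:

\begin{theorem}{\normalfont(\cite{Fr,Nw}).}\label{FN}
If $M$ carries an Anosov diffeomorphism with $\min(u,s)=1$, then $M$ is homeomorphic to a torus.
\end{theorem}

Our first result holds for all ranks and does not assume transitivity. Let $\pr\colon\tM\to M$ be the projection. If $g$ is a lift to $\tM$ of a self-map of $M$, then $\pr(\Fix g)$ is a Nielsen fixed point class of that map, and we denote its fixed point index by $\ind(g)$.

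\begin{theorem}\label{ends}
Let $f$ be an Anosov diffeomorphism of $M$. If $\pi_1(M)$ has more than one end, then some positive iterate of $f$ has a lift $g$ to $\tM$ with
$$|\ind(g^k)|\ge 2^k\quad\text{for all }k\ge1.$$
\end{theorem}

In the other direction, indices of fixed point classes are often small. Jiang \cite{J2} bounded them uniformly on graphs and surfaces. Uniform bounds fail for some aspherical manifolds \cite{ZZ}, but we need much less; compare the iterated bounds of \cite{WZZ}. Call a sequence $(a_k)$ \emph{slow} if $\limsup_k|a_{mk}|^{1/k}\le1$ for some $m\ge1$. Call a closed aspherical manifold \emph{tame} if $(\ind(g^k))_k$ is slow for every lift $g$ of a self-homotopy equivalence. The tame manifolds include all aspherical locally homogeneous Riemannian manifolds, and all aspherical manifolds whose fundamental group is virtually polycyclic, is Gromov hyperbolic, or has finite outer automorphism group (Proposition \ref{examples}).

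A homeomorphism of a connected sum need not preserve the summands, since it can slide them around one another. We show that this does not create large indices.

\begin{theorem}\label{indices}
Let $n\ge3$ and
$$M=M_1\#\cdots\#M_p\#(\#_r\,S^1\times S^{n-1}),$$
where $p+r\ge1$ and each $M_i$ is a tame aspherical $n$-manifold. Then $(\ind(g^k))_k$ is slow for every lift $g$ of a homeomorphism of $M$.
\end{theorem}

We apply these results to the following long-standing question.

\begin{question}{\normalfont(Smale \cite{Sm}; see also \cite{GR,GL}).}\label{Smale}
Is every closed manifold that carries an Anosov diffeomorphism covered by Euclidean space? In particular, is it aspherical?
\end{question}

Homological obstructions were found by Hirsch \cite{Hi}, Shiraiwa \cite{Sh}, and Ruelle and Sullivan \cite{RS}. Gogolev and Rodriguez Hertz \cite{GR} excluded various sphere bundles and products of spheres. Yano \cite{Ya}, Gogolev and Lafont \cite{GL}, and Neofytidis \cite{Ne} excluded negatively curved manifolds and certain aspherical products. Several of these results assume transitivity. The closest in method to Theorem \ref{ends} is \cite{GL}, where a semiconjugacy to a nilmanifold is used to produce too many periodic points for a lift of $f$.

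Connected sums are among the simplest non-aspherical manifolds, and to our knowledge they have not been treated. Already $T^n\#T^n$ has diffeomorphisms that act hyperbolically on the first homology, and its universal cover has infinite-dimensional homology. Moreover, $T^3\#T^3$ carries a quasi-Anosov diffeomorphism \cite{FR}. Theorems \ref{ends} and \ref{indices} together give:

\begin{theorem}\label{sums}
Let $M=M_1\#\cdots\#M_p\#(\#_r\,S^1\times S^{n-1})$, where $n\ge 2$, $p+r\ge2$ and each $M_i$ is a tame aspherical $n$-manifold. Then $M$ carries no Anosov diffeomorphism. In particular, there is none on a connected sum of two or more closed aspherical locally homogeneous manifolds.
\end{theorem}

Thus the summands can be any mixture of tori, infranilmanifolds, solvmanifolds and non-positively curved locally symmetric spaces. For transitive diffeomorphisms, and so for all volume-preserving ones, a different argument removes the tameness assumption.

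\begin{theorem}\label{transitive}
Let $f$ be a transitive Anosov diffeomorphism of $M$. If $H_j(\tM;\R)=0$ for $2\le j\le\min(u,s)$, then $\pi_1(M)$ has exactly one end.
\end{theorem}

\begin{corollary}\label{aspherical}
If a closed $n$-manifold $M$ carries a transitive Anosov diffeomorphism and $\pi_j(M)=0$ for $2\le j\le n-2$, then $M$ is aspherical. In particular, no connected sum of two or more closed aspherical manifolds carries a transitive Anosov diffeomorphism.
\end{corollary}

We do not answer Question \ref{Smale} in general. For connected sums of aspherical manifolds, the case left open is that of a non-transitive diffeomorphism together with a summand that is not tame. Conjecturally, every Anosov diffeomorphism is transitive.

\subsection*{Outline}
Section \ref{s:index} collects facts on indices and gives the examples of tame manifolds. Theorem \ref{ends} is proved in Section \ref{s:leaves}, Theorems \ref{indices} and \ref{sums} in Section \ref{s:free}, and Theorem \ref{transitive} and Corollary \ref{aspherical} in Section \ref{s:currents}.

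\section{Indices of fixed point classes}\label{s:index}

We recall the algebraic description of the index; see \cite{Ge,J1}. Let $G$ be a group and $\Phi\in\Aut(G)$. A map $F$ is \emph{$\Phi$-equivariant} if $F(\gamma x)=\Phi(\gamma)F(x)$ for all $\gamma\in G$. Let $F$ be a $\Phi$-equivariant chain map of a finite complex of finitely generated free $\Z G$-modules. The translates of a $\Z G$-basis form a $\Z$-basis $\mathcal B$, and we write $\langle Fb,b\rangle$ for the coefficient of $b\in\mathcal B$ in $Fb$. Put
\begin{equation}\label{def}
\ind(F)=\sum_{b\in\Fix\Phi\backslash\mathcal B}(-1)^{\deg b}\langle Fb,b\rangle .
\end{equation}
This finite sum is the coefficient of the twisted conjugacy class of $1$ in the Reidemeister trace of $F$. It is therefore independent of the basis, invariant under equivariant chain homotopies and homotopy equivalences, and additive for mapping cones. For a lift $g$ of a self-homotopy equivalence of a finite complex, the cellular chains of the universal cover give the index of the class $\pr(\Fix g)$.

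Suppose $G$ is of type $F$, that is, it acts freely and cocompactly on a contractible complex $E$. A $\Phi$-equivariant self-map of $E$ exists and is unique up to equivariant homotopy. We denote its index by $\ind(\Phi)$, and call $G$ \emph{tame} if $(\ind(\Phi^k))_k$ is slow for every $\Phi\in\Aut(G)$. For fundamental groups of closed aspherical manifolds this is the notion from the introduction. We use three standard rules.

\medskip

{\em 1. Inner automorphisms.} If $\Phi$ is conjugation by $\gamma$, then $\gamma$ itself is a $\Phi$-equivariant map. So $\ind(\Phi)$ is $\chi(G)$ if $\gamma=1$, and zero otherwise.

\medskip

{\em 2. Finite index subgroups.} If $\Phi$ preserves a subgroup $G'$ of finite index, then \eqref{def} gives
\begin{equation}\label{finite}
\ind(\Phi|_{G'})=[\Fix\Phi:G'\cap\Fix\Phi]\,\ind(\Phi).
\end{equation}
Every automorphism of $G$ has a power that preserves a given finite index subgroup. Hence $G$ is tame if a finite index subgroup is.

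\medskip

{\em 3. Extensions.} Let $1\to N\to G\xrightarrow{q}Q\to1$ be an extension of groups of type $F$, let $\Phi(N)=N$, and let $\bar\Phi$ be the induced automorphism of $Q$. The product formula for fiber maps \cite[Chapter IV]{J1} says that $\ind(\Phi)=0$ if $\ind(\Phi|_N)$ or $\ind(\bar\Phi)$ vanishes, and that otherwise
\begin{equation}\label{fiber}
\ind(\Phi)=[\Fix\bar\Phi:q(\Fix\Phi)]\,\ind(\Phi|_N)\,\ind(\bar\Phi),
\end{equation}
where the first factor is finite.

\begin{proposition}\label{examples}
Let $G$ be the fundamental group of a closed aspherical manifold. Then $G$ is tame in each of the following cases:
\begin{itemize}
\item[(1)] $\Out(G)$ is a torsion group;
\item[(2)] a finite index subgroup of $G$ has a virtually polycyclic normal subgroup $N$ with quotient $Q_1\times\cdots\times Q_l$, $l\ge0$. Here each $Q_i$ is the fundamental group of a closed aspherical manifold of dimension at least two, and either $Q_i$ is Gromov hyperbolic or the manifold is an irreducible locally symmetric space of non-compact type.
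\end{itemize}
\end{proposition}

Closed aspherical locally homogeneous manifolds satisfy (2), with $N$ coming from the amenable radical of the isometry group of the universal cover; see \cite{BK} and \cite[Section 6]{DS}.

\begin{proof}
Case (1) follows from the first rule. In case (2) we may assume that $G$ is itself the extension. The subgroup $N$ is characteristic, because the quotient has no non-trivial virtually polycyclic normal subgroup.

Every automorphism of $N$ has index $0$ or $\pm1$. Indeed, for $A\in\mathrm{GL}_d(\Z)$ the index is the sign of $\det(I-A)$, and $\Fix A$ is trivial when this is non-zero. The group $N$ has a characteristic finite index subgroup with a characteristic series whose factors are free abelian, so \eqref{fiber} and \eqref{finite} give the claim.

Let $\Phi\in\Aut(G)$. The $Q_i$ are centerless and directly indecomposable, so after passing to a power $\bar\Phi$ is a product of automorphisms $\Phi_i$ of the $Q_i$. If $Q_i$ is not a surface group, then $\Out(Q_i)$ is finite (see \cite{GL}), and we may assume that $\Phi_i$ is inner. If $Q_i$ is a surface group, then the indices $\ind(\Phi_i^k)$ are bounded \cite{J2}, and so are the ranks of the groups $\Fix\Phi_i^k$ \cite{JWZ}. The union of the ascending chain $(\Fix\Phi_i^{k!})_k$ is of finite index or free, so the chain stabilizes, by \cite{Ta} in the free case. We may thus assume that $\Fix\Phi_i^k=\Fix\Phi_i$ for all $k$.

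If $\ind(\Phi^k)=0$ for all $k$, we are done. Otherwise we pass to a power with $\ind(\Phi)\ne0$. The inner factors $\Phi_i$ are then trivial by the first rule. Hence $\ind(\bar\Phi^k)$ is bounded and $\Fix\bar\Phi^k=\Fix\bar\Phi$. As $\Fix\Phi\subset\Fix\Phi^k$, the first factor of \eqref{fiber} for $\Phi^k$ is at most that for $\Phi$. So $\ind(\Phi^k)$ is bounded.
\end{proof}

\section{Unstable leaves in the universal cover}\label{s:leaves}

The proof of Theorem \ref{ends} has two parts. The ends of $\tM$ force an unbounded connected piece of an unstable leaf to stay in a compact set, and such a piece produces a horseshoe in $\tM$.

\begin{proof}[Proof of Theorem \ref{ends}]
By structural stability we may assume that $f$ is smooth, and by Theorem \ref{FN} we have $u\ge2$. Fix a lift $\tf$ and a metric in which $Df$ expands $E^u$ by a factor of at least $\kappa>1$. For $x\in\tM$ let $L(x)\cong\R^u$ be its unstable leaf, with the leaf topology and the intrinsic distance $d^u$. We write $B(x,r)$ for open balls in $\tM$ and $B^u(x,r)$ for closed balls in leaves. For a small fixed $\varepsilon>0$, the sets
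$$\Delta_k(x)=\tf^k\big(B^u(\tf^{-k}x,\varepsilon)\big)$$
are embedded discs that depend continuously on $x$ in the $C^1$ topology, and
\begin{equation}\label{discs}
B^u(x,\kappa^k\varepsilon)\subset\Delta_k(x)\subset B^u(x,\|Df\|^k\varepsilon).
\end{equation}

Let $Y(x,r)$ be the path component of $x$ in $L(x)\cap B(x,r)$, and put
$$Z(r)=\{x\in\tM: Y(x,r)\text{ is $d^u$-unbounded}\},\qquad Z=\bigcup_{r>0}Z(r).$$
These sets are invariant under deck transformations and have the following properties.
\begin{itemize}
\item[(a)] If $x_i\to x$ and the $d^u$-diameters of $Y(x_i,r)$ tend to infinity, then $x\in Z(r+1)$. In particular, $\overline{Z(r)}\subset Z(r+1)$.
\item[(b)] If $x\in Z(r)$, then $Y(x,r)\subset Z(2r)$.
\end{itemize}
For (a), fix $D$, and $k$ with $\kappa^k\varepsilon>D+1$. For large $i$ there is a path in $Y(x_i,r)\cap B^u(x_i,D)$ from $x_i$ to a point at leaf distance $D$. Since $\Delta_k(x_i)\to\Delta_k(x)$, a nearby path in $L(x)\cap B(x,r+1)$ joins $x$ to a point at leaf distance at least $D-1$. For (b), note that $Y(x,r)\subset Y(y,2r)$ whenever $y\in Y(x,r)$.

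\begin{lemma}\label{nonempty}
The set $Z$ is not empty.
\end{lemma}

\begin{proof}
Suppose it is. By (a) and the compactness of $M$, for each $r$ the sets $Y(x,r)$ have uniformly bounded $d^u$-diameter.

Choose a compact set $K$ with $\tM-K=U_1\sqcup U_2$, where $U_1$ and $U_2$ are open and unbounded. Let $L$ be a leaf and $X$ a connected subset of $L\cap K$. The open $1$-neighborhood of $X$ in $L$ is path connected, so $X\subset Y(x,\diam K+2)$ for $x\in X$. By \eqref{discs} there is a $k$, independent of $L$ and $X$, such that $X\subset\Delta_k(x)$. Put $R=\|Df\|^k\varepsilon$.

We claim that if $a\in U_1$ and $b\in U_2$ lie on one leaf $L$, then $a$ or $b$ is within distance $R$ of $K$. Let $V$ be the component of $L-K$ containing $a$, and let $W$ be the component of $L-\overline V$ containing $b$. The sets $\overline W$ and $L-W$ are closed and connected, and they cover $L$. Since $\R^u$ is unicoherent, their intersection $\partial W$ is connected. It lies in $K$ and separates $a$ from $b$. Hence $\partial W\subset\Delta_k(x)$ for some $x\in K$. As $u\ge2$, the set $L-\Delta_k(x)$ is connected, so it cannot contain both $a$ and $b$. This proves the claim.

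Let $O_i$ be the union of the leaves that contain a point of $U_i$ at distance more than $R$ from $K$. The sets $O_1$ and $O_2$ are open and non-empty, and they are disjoint by the claim. A leaf outside $O_1\cup O_2$ would be bounded in $\tM$, and so would lie in $Z$. Thus $\tM=O_1\sqcup O_2$, which contradicts connectedness.
\end{proof}

Since $f$ need not be transitive, we next arrange that the past of such a piece of leaf stays near a single basic set.

\begin{lemma}\label{basic}
There is a basic set $\Lambda$ of $f$ with the following property. For every $\delta>0$ there is a subset $Y$ of a leaf, bounded in $\tM$ and $d^u$-unbounded, such that $\pr(\tf^{-t}Y)$ lies in the $\delta$-neighborhood of $\Lambda$ for all $t\ge0$.
\end{lemma}

\begin{proof}
An Anosov diffeomorphism satisfies Axiom A and has no cycles. So its basic sets can be ordered as $\Lambda_1,\dots,\Lambda_l$ in such a way that there is a filtration by compact sets $\emptyset=W_0\subset\cdots\subset W_l=M$ with $f(W_i)\subset\operatorname{int}W_i$,
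$$\bigcap_{t\in\Z}f^t(W_i-\operatorname{int}W_{i-1})=\Lambda_i\quad\text{and}\quad A_i:=\bigcap_{t\ge0}f^t(W_i)=\bigcup_{j\le i}W^u(\Lambda_j);$$
see \cite{Shub}. Each $A_i$ is a closed union of unstable leaves.

Let $i$ be the least index for which $A_i$ meets $\pr(Z)$, and choose $x\in Z(r)$ over $A_i$. Let $X$ be the closure of $\pr(Y(x,r))$. By (a) and (b) we have $X\subset A_i\cap\pr(Z(2r+1))$, so $X$ misses $A_{i-1}$. By compactness $X$ misses $f^j(W_{i-1})$ for some $j$. Hence $f^{-j}(X)$ lies in the compact set $Q=A_i-\operatorname{int}W_{i-1}$. The sets $f^{-t}(Q)$ decrease to $\Lambda_i$, so we can take $\Lambda=\Lambda_i$ and $Y=\tf^{-t}Y(x,r)$ with $t$ large.
\end{proof}

Choose $\eta>0$ so small that $\pr$ is injective on balls of radius $2\|Df\|\eta$, and that points of one leaf with $\eta\le d^u\le\|Df\|\eta$ are at least $\eta/2$ apart in $\tM$. By the closing lemma there is $\delta<\eta/8$ such that every periodic $3\delta$-pseudo-orbit of $f$ is $\eta/8$-shadowed by a periodic orbit of the same period. Take $\Lambda$ and $Y$ from Lemma \ref{basic}.

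The set $Y$ contains infinitely many points at mutual leaf distance at least $\eta$, and it is bounded in $\tM$. So there are $a,b\in Y$ with $d(a,b)<\delta$ and $d^u(a,b)\ge\eta$. Choose $t$ with $d^u(\tf^{-t}a,\tf^{-t}b)<\delta$, and put $a_j=\tf^{j-t}a$ and $b_j=\tf^{j-t}b$. At the first time $j_0\ge0$ with $d^u(a_{j_0},b_{j_0})\ge\eta$ we have
\begin{equation}\label{apart}
d(a_{j_0},b_{j_0})\ge\eta/2,
\end{equation}
and therefore $j_0<t$. Both $\pr(a)$ and $\pr(a_0)$ are $\delta$-close to $\Lambda$, on which $f$ is transitive. Hence there are $c\in\tM$, $t'\ge1$ and a deck transformation $\gamma$ with
$$d(c,a)<2\delta\quad\text{and}\quad d(\gamma\tf^{t'}c,a_0)<2\delta.$$
Put $g=\gamma\tf^{t+t'}$ and consider the two blocks
$$(a_0,\dots,a_{t-1},c,\dots,\tf^{t'-1}c),\qquad(b_0,\dots,b_{t-1},c,\dots,\tf^{t'-1}c).$$
Each of the $2^k$ words of length $k$ in these blocks projects to a periodic $3\delta$-pseudo-orbit. Shadow it by a periodic point, and let $x$ be the lift of this point within $\eta/4$ of $a_0$. By induction on $i$, the $\tf$-orbit of $g^ix$ follows the next block of the word to within $\eta/8$, and $g^{i+1}x$ is again within $\eta/4$ of $a_0$. Thus $g^kx=x$. By \eqref{apart}, different words give different points $x$, and their projections are different as well. So the class $\pr(\Fix g^k)$ has at least $2^k$ points.

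The index of a fixed point of $g^k$ is $(-1)^u$ times the sign of $\det(Dg^k|_{E^u})$. The bundle $E^u$ is orientable over $\tM$, so this sign is the same at all fixed points of $g^k$. Hence $|\ind(g^k)|\ge2^k$.
\end{proof}

\section{Automorphisms of free products}\label{s:free}

In this section $G=G_1*\cdots*G_p*F_r$, where $p+r\ge1$, $F_r$ is free of rank $r$, and the $G_i$ are one-ended groups of type $F$. By the Kurosh theorem, every non-trivial free factor of $G$ has the same form, and $\Aut(G)$ permutes the set $\mathcal A$ of conjugates of the $G_i$. We measure the contribution of these factors to the index by
$$\sigma(\Phi)=\sum_A\ind(\Phi|_A),$$
where $A$ runs over the $\Fix\Phi$-conjugacy classes of $\Phi$-invariant members of $\mathcal A$.

Let $G$ act cocompactly on a simplicial tree $S$ with trivial edge stabilizers. Let $V$ be the set of vertices $v$ whose stabilizer $B_v$ is non-trivial. Suppose $\Phi$ permutes the $B_v$, and let $F\colon S\to S$ be a $\Phi$-equivariant map sending vertices to vertices. The relative complex $C_*(S,V)$ is free, and we write $\ind(F;S,V)$ for the index of $F$ on it. Then
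\begin{equation}\label{tree}
\ind(\Phi)=\ind(F;S,V)+\sum_v\ind(\Phi|_{B_v}),\qquad\sigma(\Phi)=\sum_v\sigma(\Phi|_{B_v}),
\end{equation}
where $v$ runs over the $\Fix\Phi$-orbits of fixed vertices in $V$. For the first formula, replace each $v\in V$ equivariantly by a contractible free cocompact $B_v$-complex $E_v$. This gives a contractible complex $E$, and $F$ lifts to a $\Phi$-equivariant map of $E$ sending $E_v$ to $E_{Fv}$. Now split the sum \eqref{def} according to whether a cell lies in some $E_v$. When $\{B_v\}=\mathcal A$, this also shows that $\sigma(\Phi)$ has only finitely many non-zero terms. The second formula holds because each member of $\mathcal A$ lies in exactly one $B_v$.

\begin{proposition}\label{slow}
If $G_1,\dots,G_p$ are tame, then for every $\Phi\in\Aut(G)$ the sequences $(\ind(\Phi^k))_k$ and $(\sigma(\Phi^k))_k$ are slow.
\end{proposition}

\begin{proof}
We use induction on $p+r$. The case $p+r=1$ is clear. Otherwise choose a maximal proper $\Phi$-invariant free factor system that carries the $G_i$. Then $\Phi$ is irreducible relative to this system. The train track theorem (\cite{BH} for free groups, \cite[Section 8]{FM} for free products; see also \cite{CT}) provides $S$ and $F$ as above, where the $B_v$ are the members of the system and $S$ has a $G$-invariant metric, such that one of the following holds:
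\begin{itemize}
\item[$\bullet$] $F$ is a simplicial isometry;
\item[$\bullet$] there is $\lambda>1$ such that, for all $k\ge1$, the map $F^k$ is injective on each edge and multiplies lengths in it by $\lambda^k$.
\end{itemize}
The inductive hypothesis applies to each $B_v$.

A \emph{direction} is a germ of segments leaving a point, and a \emph{turn} is a pair of distinct directions at one point. Directions have trivial stabilizers, and those based at vertices form finitely many $G$-orbits. A turn is \emph{illegal} if some $F^k$ identifies its two directions, and a segment is \emph{legal} if it has no illegal turn. In the second case illegal turns occur only at vertices, $F$ maps legal segments to legal segments and stretches them by $\lambda$, and each edge contains at most one fixed point of $F^k$.

The next lemma is a version of the finiteness of indivisible Nielsen paths; compare \cite{BH,CT,FMS}. Its first step is from \cite{BH}. We give a proof because we need all periods at once, and $S$ need not be locally finite.

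\begin{lemma}\label{nielsen}
Suppose we are in the second case. There is a finite union $\mathcal E$ of $G$-orbits in $S$ such that, whenever $F^k$ has at least two fixed points, each of them lies in $\mathcal E$ and has a direction fixed by $F^k$.
\end{lemma}

\begin{proof}
The map $F$ is a $\lambda$-Lipschitz quasi-isometry of a tree. So there is $C_0$ such that $F([x,y])$ lies in the $C_0$-neighborhood of $[Fx,Fy]$ for all $x,y$. For $F^k$ the corresponding constant is $C(\lambda^k-1)$, where $C=C_0/(\lambda-1)$. Write $F_\#[x,y]=[Fx,Fy]$. Call a segment \emph{balanced} if its length is at most $2C$ and it has exactly one illegal turn, located at its midpoint. Let $\mathcal N$ be the $G$-invariant set of segments $\rho$ such that $F^j_\#\rho$ is balanced for all $j\ge0$.

\medskip

{\em Step 1. Let $x\ne y$ be fixed by $F^k$, with no fixed point between them. Then $\rho=[x,y]$ belongs to $\mathcal N$, and its direction at $x$ is fixed.}

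Cut $\rho$ at its illegal turns into legal pieces $\rho_0,\dots,\rho_l$. Since legal segments are stretched, $l\ge1$. The $l+1$ legal sets $F^k(\rho_i)\cap\rho$ cover $\rho$, and each lies in a single piece. So each of them is a whole piece, and different $i$ give different pieces. The first contains $x$ and consecutive ones meet, so $F^k(\rho_i)\supset\rho_i$ for all $i$. Hence every piece contains a fixed point, which forces $l=1$. It also follows that the direction at $x$ is fixed.

Let $z$ be the point of the illegal turn. The median of $x$, $y$ and $F^kz$ divides $\rho$ into two legal segments, so it equals $z$. Therefore
$$(\lambda^k-1)\,d(x,z)=d(z,F^kz)=(\lambda^k-1)\,d(y,z).$$
The middle term is the distance from $F^kz$ to $\rho$, and so is at most $C(\lambda^k-1)$. Thus $\rho$ is balanced. Each $F^j_\#\rho$ also has distinct endpoints fixed by $F^k$ and exactly one illegal turn, so the same computation applies to it.

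\medskip

Let $P$ be the set of points whose distance from some vertex is at most $C$ and is a sum of edge lengths, the empty sum included. The set $P\cup F(P)$ contains all vertices and is a finite union of $G$-orbits. Choose $\varepsilon>0$ such that its distinct points are more than $(\lambda+1)\varepsilon$ apart. Call $\rho\in\mathcal N$ \emph{thick} if no vertex in its interior is within $\varepsilon$ of an endpoint.

\medskip

{\em Step 2. If $\rho=[x,y]\in\mathcal N$ and no $F^j_\#\rho$ is thick, then $x\in P$.}

If a member of $\mathcal N$ is not thick, then its half-length exceeds a sum of edge lengths by at most $\varepsilon$. Its midpoint is a vertex, so both of its endpoints are within $\varepsilon$ of $P$. Thus there are $x_j\in P$ with $d(x_j,F^jx)\le\varepsilon$ for all $j$. We get $d(Fx_j,x_{j+1})\le(\lambda+1)\varepsilon$, so $Fx_j=x_{j+1}$. Each segment $[x_j,F^jx]$ lies in an edge, and hence $d(x_j,F^jx)=\lambda^jd(x_0,x)$. This forces $x=x_0$.

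\medskip

{\em Step 3. There are finitely many $G$-orbits of thick segments.}

Let $\rho=[x,y]$ be thick, with midpoint $z$. Its two end pieces of length $\varepsilon$ lie in edges $e$ and $e'$. Fix $m$ such that $\lambda^m\varepsilon-C$ is more than twice the maximal edge length. The segments $[F^mx,F^mz]$ and $[F^my,F^mz]$ have the same length, and they coincide outside initial pieces of length at most $C$. Hence $F^m(e)$ and $F^m(e')$ share an edge. Since $G$ acts freely on edges with finitely many orbits, there are only finitely many $G$-orbits of such pairs $(e,e')$.

The pair $(e,e')$ determines $z$, as the only illegal turn in the convex hull of $e\cup e'$. Suppose two thick segments $\rho$ and $\rho'$ have the same pair, and have half-lengths $\ell<\ell'$. Then $F^j_\#\rho'$ has length at least $2\lambda^j(\ell'-\ell)$ for all $j$, which contradicts $\rho'\in\mathcal N$. So the pair determines the segment, and Step 3 follows.

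\medskip

The map $F_\#$ acts on the set of $G$-orbits in $\mathcal N$, and by Step 3 only finitely many of its finite cycles contain a thick orbit. Let $\mathcal E$ consist of $P$ and the endpoints of the segments in those cycles. The segments of Step 1 are periodic under $F_\#$, so their endpoints lie in $\mathcal E$ by Step 2.
\end{proof}

We now show that $\ind(F^k;S,V)$ is bounded. The observation we need is that if $F^k$ fixes two objects $o$ and $\gamma o$ with trivial stabilizers, then $\gamma\in\Fix\Phi^k$. Every term of \eqref{def} is $0$ or $\pm1$. In the isometric case the non-zero terms come from invariant cells, so their number is at most the number of $G$-orbits of cells.

In the second case a non-zero term comes either from a fixed vertex outside $V$, or from an edge $e$ with $F^k(e)\supset e$. Such an edge contains a unique fixed point $x$, and if $x$ is an endpoint, then the direction of $e$ at $x$ is fixed. So each contributing cell is determined by a fixed object with trivial stabilizer: a vertex outside $V$, a direction at a vertex, or an interior point of an edge. By Lemma \ref{nielsen}, the number of $G$-orbits containing such objects is bounded independently of $k$. By the observation, so is the number of non-zero terms.

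It remains to treat the sums over $v$ in \eqref{tree}. Let $a$ denote either $\ind$ or $\sigma$. If $F$ has at most one periodic point, then the sum for $\Phi^k$ is either empty for all $k$, or equal to $a(\Phi^k|_{B_v})$ for a single vertex $v$ fixed by $F$. It is then slow by induction.

Otherwise, choose $m$ such that $F^m$ has two fixed points and preserves each $F$-periodic $G$-orbit of directions based in $V$. Represent these orbits by directions $d_1,\dots,d_l$ at vertices $v_1,\dots,v_l$. Choose $\gamma_j$ with $\gamma_jF^md_j=d_j$, and put $\Psi_j=\gamma_j\Phi^m(\cdot)\gamma_j^{-1}$. Then $\Psi_j$ preserves $B_{v_j}$.

Let $v\in V$ be fixed by $F^{mk}$. It has a fixed direction, by Lemma \ref{nielsen} or because the fixed set of an isometry is a subtree. Write this direction as $\gamma d_j$. The maps $\gamma^{-1}F^{mk}\gamma$ and $(\gamma_jF^m)^k$ differ by an element of $G$ and both fix $d_j$, so this element is trivial. Hence conjugation by $\gamma$ identifies $\Psi_j^k|_{B_{v_j}}$ with $\Phi^{mk}|_{B_v}$. By the observation, each $j$ occurs for at most one $\Fix\Phi^{mk}$-orbit of vertices. Therefore
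$$\Big|\sum_va(\Phi^{mk}|_{B_v})\Big|\le\sum_{j=1}^l\big|a(\Psi_j^k|_{B_{v_j}})\big|.$$
The right side is slow by induction, since a finite sum of slow sequences is slow. The proposition now follows from \eqref{tree}.
\end{proof}

A connected sum differs from the classifying space of its fundamental group by the homology carried by the connecting spheres. Poincar\'e duality computes the resulting correction to the index.

\begin{proposition}\label{duality}
Let $M$ be a closed $n$-manifold, $n\ge3$, with $\pi_1(M)=G$ and with $(n-2)$-connected universal cover. If $g$ is a $\Phi$-equivariant lift of a homeomorphism of $M$, then
$$\ind(g)=\ind(\Phi)\pm\big(\ind(\Phi^{-1})-\sigma(\Phi^{-1})\big).$$
\end{proposition}

\begin{proof}
Take a tree $S$ with $\{B_v\}=\mathcal A$, the associated complex $E$, and a $G$-equivariant cellular map $c\colon\tM\to E$. Up to equivariant homotopy, $c$ intertwines $g$ with a $\Phi$-equivariant self-map of $E$. So the mapping cone of $C_*(\tM)\to C_*(E)$ has a $\Phi$-equivariant self-map of index $\ind(\Phi)-\ind(g)$.

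As $\tM$ is non-compact and $(n-2)$-connected, the only homology of the cone is $H=H_{n-1}(\tM)$, in degree $n$, and the self-map acts on it by $g_*$. Up to a shift, the cone is therefore homotopy equivalent to any free resolution of $H$. It follows that $\ind(\Phi)-\ind(g)$ equals, up to sign, the index of any $\Phi$-equivariant lift of $g_*$ to a finite free resolution of $H$.

Let $P^*$ be the complex of finitely supported cochains of $(S,V)$, or equivalently of $(E,\bigsqcup_vE_v)$. Each $E_v$ is contractible and one-ended, so $H^0_c(E_v)=H^1_c(E_v)=0$. Also $H^0_c(E)=0$. We obtain a free resolution
$$0\to P^0\to P^1\to H^1_c(E)\to0.$$
Let $F'$ be a $\Phi^{-1}$-equivariant self-map of $S$ sending vertices to vertices. The groups $H^1_c(E)$ and $H^1_c(\tM)$ both equal $H^1(G;\Z G)$, and $c^*$ identifies the action of $(F')^*$ on the former with that of $(g^{-1})^*$ on the latter. Poincar\'e duality identifies $H^1_c(\tM)$ with $H$ and $(g^{-1})^*$ with $\pm g_*$, after twisting the action of $G$ by the orientation character.

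This twist changes the $\Z$-basis of $P^*$ only by signs, and the transpose $(F')^*$ has the same diagonal coefficients as $F'$. Since $\Fix\Phi=\Fix\Phi^{-1}$, formula \eqref{def} gives
$$\ind(\Phi)-\ind(g)=\pm\ind(F';S,V).$$
By \eqref{tree}, $\ind(F';S,V)=\ind(\Phi^{-1})-\sigma(\Phi^{-1})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{indices}]
We have $\pi_1(M)=\pi_1(M_1)*\cdots*\pi_1(M_p)*F_r$, and each $\pi_1(M_i)$ is one-ended, of type $F$ and tame. The universal cover $\tM$ is a connected sum, along a tree, of contractible $n$-manifolds and $n$-spheres. It is therefore $(n-2)$-connected. Apply Proposition \ref{duality} to each $g^k$, and Proposition \ref{slow} to $\Phi$ and to $\Phi^{-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sums}]
For $n=2$ the result follows from Theorem \ref{FN}. For $n\ge3$ the group $\pi_1(M)$ is a non-trivial free product, so it has more than one end. An Anosov diffeomorphism would give, by Theorem \ref{ends}, a lift $g$ for which $(\ind(g^k))_k$ is not slow. This contradicts Theorem \ref{indices}. The last statement follows from Proposition \ref{examples}.
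\end{proof}

\section{Ruelle--Sullivan classes in infinite covers}\label{s:currents}

Let $f$ be a transitive Anosov diffeomorphism that preserves orientations of $E^u$ and $E^s$. We use the following results from \cite{RS}; see also \cite[Chapter 20]{KH}. Each of the two invariant foliations has a holonomy-invariant transverse measure of full support, and the local product of these measures is an $f$-invariant finite measure $\mu$. Integration along the leaves defines closed currents $\mathcal C^u$ and $\mathcal C^s$, of dimensions $u$ and $s$, with
$$f_*\mathcal C^u=\theta\,\mathcal C^u,\qquad f_*\mathcal C^s=\theta^{-1}\mathcal C^s,\qquad\theta>1.$$
Their homology classes have non-zero intersection number.

We will carry part of this intersection to the cover of $M$ associated with a single one-ended factor of $\pi_1(M)$. There it prevents mass from escaping to infinity, which is incompatible with the Hopf argument.

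\begin{proof}[Proof of Theorem \ref{transitive}]
The hypotheses and the number of ends are unchanged if we pass to a finite cover, an iterate or the inverse, or replace $f$ by a nearby smooth diffeomorphism. By this and Theorem \ref{FN}, we may assume that $f$ is smooth, that it preserves orientations of $E^u$ and $E^s$, and that $2\le s\le u$. We use real coefficients.

Suppose $G=\pi_1(M)$ is not one-ended. By Dunwoody's theorem \cite{Du}, $G$ is the fundamental group of a finite graph of groups with finite edge groups, whose vertex groups have at most one end. Let $G_1,\dots,G_p$ be the infinite vertex groups. They have infinite index, and they represent the conjugacy classes of maximal finitely generated one-ended subgroups of $G$. So, after passing to an iterate, $f$ lifts to each cover $\tM/G_i$.

Since $H_j(\tM)=0$ for $1\le j\le s$, we have $H_s(M)=H_s(G)$ and $H_s(\tM/G_i)=H_s(G_i)$. The edge groups are finite and $s\ge2$, so the Mayer--Vietoris sequence gives an $f_*$-invariant decomposition
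$$H_s(M)=\bigoplus_{i=1}^pH_s(\tM/G_i).$$
Each component of $[\mathcal C^s]$ is multiplied by $\theta^{-1}$ under $f_*$, and some component has non-zero intersection with $[\mathcal C^u]$. Let $\widehat M$ be the corresponding infinite cover, and let $h$, $\mathcal C$ and $\hat\mu$ be the lifts of $f$, $\mathcal C^u$ and $\mu$ to it. Represent the Poincar\'e dual of that component by a closed compactly supported $u$-form $\omega$ on $\widehat M$. Then
$$\mathcal C(\omega)\ne0\quad\text{and}\quad\theta^{-1}h^*\omega=\omega+d\beta$$
for some compactly supported form $\beta$.

\begin{lemma}\label{trapped}
There is a smooth compactly supported function $\chi$ on $\widehat M$ such that
$$\big|\mathcal C\big((\chi\circ h^{-k})\,\omega\big)-\mathcal C(\omega)\big|\le\tfrac12|\mathcal C(\omega)|\quad\text{for all }k\ge0.$$
\end{lemma}

\begin{proof}
Iteration gives $\theta^{-k}(h^k)^*\omega=\omega+\sum_{j<k}\theta^{-j}d\big((h^j)^*\beta\big)$. Multiply by a function $\chi$ and apply $\mathcal C$. Since $\mathcal C$ is closed and $h_*\mathcal C=\theta\,\mathcal C$, we obtain
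$$\mathcal C\big((\chi\circ h^{-k})\,\omega\big)=\mathcal C(\chi\omega)-\sum_{j=0}^{k-1}\mathcal C\big(d(\chi\circ h^{-j})\wedge\beta\big).$$
The current $\mathcal C$ depends only on the restriction of a form to $E^u$. On $E^u$ the form $d(\chi\circ h^{-j})$ has norm at most $\kappa^{-j}\|d\chi\|_\infty$, with $\kappa>1$ as in Section \ref{s:leaves}. So the sum is bounded by a constant times $\|d\chi\|_\infty$, where the constant is independent of $k$ and $\chi$. As $\widehat M$ is complete, we can choose a compactly supported $\chi$ that equals $1$ on the support of $\omega$ and has arbitrarily small $\|d\chi\|_\infty$.
\end{proof}

We apply the Hopf argument to $\chi$. By Birkhoff's theorem for the $\sigma$-finite invariant measure $\hat\mu$, the limits
$$\chi^\pm=\lim_{N\to\infty}\frac1N\sum_{k=0}^{N-1}\chi\circ h^{\pm k}$$
exist almost everywhere and are integrable. They agree almost everywhere, since each is the orthogonal projection of $\chi$ to the invariant functions in $L^2(\hat\mu)$. By uniform continuity of $\chi$, the existence and the value of $\chi^-$ at a point depend only on its unstable leaf. The same holds for $\chi^+$ and stable leaves.

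The measure $\hat\mu$ is locally a product, so Fubini's theorem shows that $\chi^-$ is almost everywhere constant in each product box. Since $\hat\mu$ has full support and $\widehat M$ is connected, the constant is the same in all boxes. Since $\chi^-$ is integrable and $\hat\mu(\widehat M)=\infty$, it is zero.

Thus in every box $\chi^-$ vanishes on almost every unstable plaque, with respect to the transverse measure that defines $\mathcal C$. By dominated convergence,
$$\frac1N\sum_{k=0}^{N-1}\mathcal C\big((\chi\circ h^{-k})\,\omega\big)\longrightarrow0.$$
This contradicts Lemma \ref{trapped}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{aspherical}]
By Theorem \ref{FN} we may assume that $2\le\min(u,s)\le n-2$. The cover $\tM$ is $(n-2)$-connected, so it has one end by Theorem \ref{transitive}. Hence $H_n(\tM;\Z)=0$ and $H_{n-1}(\tM;\Z)\cong H^1_c(\tM;\Z)=0$, and $\tM$ is contractible.

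A connected sum of two or more closed aspherical $n$-manifolds, $n\ge3$, has an $(n-2)$-connected universal cover with more than one end. It is therefore not aspherical, and carries no transitive Anosov diffeomorphism. For $n=2$ such a sum is not a torus, and Theorem \ref{FN} applies.
\end{proof}

\end{document}
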